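\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\re}{\operatorname{Re}}

\title{Exact restriction norms for the paraboloid over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the exact $L^p\to L^r$ norm of the Fourier extension operator for the paraboloid over a large finite field, and show that its maximizers are the multiples of additive characters. In three dimensions, with $-1$ not a square, the formula holds throughout the interior of the range of uniform boundedness. In every dimension it holds at all interior points with $p\le 2$. The proof combines a general passage from uniform bounds to exact norms with bounds in the optimal range, whose main ingredient is the Hodge index theorem.
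\end{abstract}

\section{Introduction}

For a hypersurface in $\mathbb{R}^n$ carrying a measure $d\sigma$, a restriction inequality is, in dual form, a bound $\|(fd\sigma)^\vee\|_{L^r}\le C\|f\|_{L^p(d\sigma)}$. One can ask for which exponents such a bound holds. One can also ask for the least $C$ and for the functions attaining it. For the Euclidean paraboloid the natural candidates are Gaussians, but Christ and Quilodr\'an \cite{CQ} showed that these can be extremal only when $p=1$ or $p=2$. Mockenhaupt and Tao \cite{MT} transferred the first question to finite fields. This paper concerns the second question in that setting, where the natural candidates turn out to be extremal for an open set of exponents.

Let $F$ be a field of odd order $q$, and let $e$ be a nontrivial additive character of $F$. We give $F^n$ the counting measure and write $F_*^n$ for its dual. The paraboloid $\PP=\{(\gamma,\gamma\cdot\gamma):\gamma\in F_*^{n-1}\}$ carries the uniform probability measure $d\sigma$. The extension operator is
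\[
\E f(x)=(fd\sigma)^\vee(x)=\frac1{|\PP|}\sum_{\xi\in\PP}f(\xi)e(x\cdot\xi),
\]
and $\R(p\to r)$ is its norm from $L^p(\PP,d\sigma)$ to $L^r(F^n)$. This norm is nonincreasing in both exponents, and $\R(1\to\infty)=1$. Plancherel's theorem gives $\|\E f\|_2^2=q\|f\|_2^2$. We write $p'$ for the conjugate exponent. Constants implied by $\ll$ may depend on $n$ and the exponents, but not on $F$.

A \emph{character} is a function $\xi\mapsto e(a\cdot\xi)$ on $\PP$, with $a\in F^n$. Its extension is a translate of $K=\E1$. By the evaluation of Gauss sums,
\begin{equation}\label{kernel}
K(0)=1,\qquad K(x)=0\ \ (x\ne0,\ x_n=0),\qquad |K(x)|=q^{-(n-1)/2}\ \ (x_n\ne0).
\end{equation}
Consequently
\begin{equation}\label{lower}
\R(p\to r)^r\ge\|K\|_r^r=1+\beta,\qquad \beta:=(q-1)\,q^{(n-1)(1-r/2)}.
\end{equation}
Let $k$ be the largest dimension of a subspace on which $\gamma\cdot\gamma$ vanishes, and put $r_n=2(n-k)/(n-k-1)$. Explicitly,
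\[
r_n=\begin{cases}
2(n+2)/n & \text{if $n$ is even},\\
2(n+3)/(n+1) & \text{if $n\equiv3 \pmod 4$ and $-1$ is not a square},\\
2(n+1)/(n-1) & \text{otherwise}.
\end{cases}
\]
Testing on a constant and on the indicator of such a subspace shows that $\R(p\to r)\ll1$ requires
\begin{equation}\label{necessary}
r\ge\frac{2n}{n-1}\qquad\text{and}\qquad r\ge\frac{r_np'}2.
\end{equation}

Lewko and Lewko \cite{LL} proved $\R(8/5\to4)\ll1$ and $\R(2\to18/5)\ll1$ when $n=3$ and $-1$ is not a square. For $n\ge4$, in the first two cases above, they proved $\R(\frac{4n}{3n-2}\to4)\ll1$ and $\R(2\to\frac{2n^2}{n^2-2n+2})\ll1$. These results removed logarithms from estimates in \cite{MT,IK}. In three dimensions the $L^2$ range has since been extended to $r>32/9$ (see \cite{LB}), and to $r>10/3$ over prime fields \cite{LST,MX}. The conjectured range is $r\ge3$. The exponent $r_n$ has been reached in even dimensions $n\ge6$ \cite{IKL,LB}, and in the third case above it is the Stein--Tomas exponent \cite{MT}. The exact norms in the literature that we know of concern even integer exponents. They are due to Gonz\'alez-Riquelme and Oliveira e Silva \cite{GO}, who treat $\R(2\to4)$ for $n=3$ among other cases, to Ronda \cite{Ro} for quadratic surfaces, and to Biswas et al.\ \cite{BCF} for the moment curve.

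Our method has two parts. The first converts a bound at one exponent into an exact formula at every larger exponent. The extension of a near-maximizer must have a peak of almost the greatest possible height, so the function is close to a character. A second-order expansion then finishes the argument. This scheme is familiar from Bianchi and Egnell \cite{BE}, and peaks are separated by almost orthogonality in \cite{PX}.

The second part supplies bounds in the optimal range, which goes beyond the results just quoted. In three dimensions we express $\E f$ through intersection numbers of lines on the Hermitian surface. The Hodge index theorem, used in the spirit of Weil's work on curves, then bounds the mass of $\E f$ on any surface of low degree, and the polynomial method \cite{Dv} provides the surface. A polynomial involving a slope variable also appears in \cite{LST}. Higher dimensions are reduced to dimensions two and three by splitting off an isotropic subspace, an idea taken from \cite{LK}, and applying a version of Bourgain's bush argument \cite{Bo}.

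Our results are as follows.

\begin{theorem}\label{thm:three}
Let $n=3$ and suppose that $-1$ is not a square in $F$. If $1<p\le\infty$ and $\max(3,3p'/2)<r<\infty$, then for all $q\ge q_0(p,r)$,
\[
\R(p\to r)=\bigl(1+(q-1)q^{2-r}\bigr)^{1/r},
\]
and the maximizers are exactly the nonzero multiples of characters. Moreover, $\R(p\to r)\le4$ for every $q$ and every $r\ge\max(3,3p'/2)$.
\end{theorem}

By \eqref{necessary}, the norm is unbounded outside this closed range. In particular, the estimate $\R(2\to18/5)\ll1$ of \cite{LL} becomes the identity $\R(2\to18/5)=(1+(q-1)q^{-8/5})^{5/18}$ for large $q$. In general dimension we have:

\begin{theorem}\label{thm:all}
Let $n\ge2$ and let $F$ be any field of odd order. If $1<p\le\infty$ and $r_n\max(1,p'/2)<r<\infty$, then for all $q\ge q_0(n,p,r)$,
\[
\R(p\to r)=\bigl(1+(q-1)q^{(n-1)(1-r/2)}\bigr)^{1/r},
\]
and the maximizers are exactly the nonzero multiples of characters.
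\end{theorem}

For $p\le2$ the threshold is again optimal by \eqref{necessary}. The range contains the $L^2$ estimates of \cite{LL} in all dimensions, and their $L^4$ estimate for odd $n>3$. Both theorems rest on the following statement, which also gives stability. Let $d(f)$ be the $L^p$ distance from $f$ to the set of multiples of characters.

\begin{theorem}\label{thm:transfer}
Let $n\ge2$ and $1<p\le r_0<r<\infty$. Suppose that $\R(p\to r_0)\ll_\epsilon q^\epsilon$ for every $\epsilon>0$, on a family of fields of unbounded odd order. Then there is $c>0$ such that, for all sufficiently large fields in the family,
\begin{equation}\label{stable}
\|\E f\|_r^r\le1+\beta-c\,d(f)^{\max(2,p)}\qquad\text{whenever }\|f\|_p=1.
\end{equation}
For these fields and every $\tilde p\ge p$ we have $\R(\tilde p\to r)^r=1+\beta$, and the maximizers are exactly the nonzero multiples of characters.
\end{theorem}

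The formula cannot be extended to the whole boundary. Let $n=3$ and let $f$ be the indicator of the four points of $\PP$ above $\{0,1\}^2$. These points give $36$ solutions of $a+b=c+d$, so $\|\E f\|_4^4=36q^{-5}$, while $\|f\|_{8/5}^4=32q^{-5}$. Since $9/8>1+(q-1)q^{-2}$ for $q\ge7$, characters are not extremal at the endpoint $(8/5,4)$ of \cite{LL}.

Three questions are not settled here. We do not determine the norm for small fields. We do not determine it on the boundary; at the critical point of Theorem \ref{thm:three} we prove only $(2-1/q)^{1/3}\le\R(2\to3)\le4$. Finally, when $k\ge1$ there remain exponents with $p>2$ and $2n/(n-1)<r\le r_n$. For these, Theorem \ref{thm:transfer} gives the exact formula only conditionally on a uniform bound, which we do not prove.

\section{A Uniform Bound for the Paraboloid in $F_*^3$}

In this section $n=3$ and $-1$ is not a square. We prove the bound needed for Theorem \ref{thm:three}, in the following form.

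\begin{proposition}\label{prop:three}
Every $f:\PP\to\mathbb{C}$ satisfies $\|\E f\|_3\le4\|f\|_2$.
\end{proposition}

Identify $F^2$ with $\mathbb{F}_{q^2}=F(\sqrt{-1})$, so that $\gamma\cdot\gamma$ becomes the norm form. After rescaling $x$,
\[
\E f(x,t)=q^{-2}\sum_{\xi\in\mathbb{F}_{q^2}}f(\xi)\,e(\Phi(x,t,\xi)),\qquad
\Phi(x,t,\xi)=x\xi^q+x^q\xi+t\xi^{q+1},
\]
for $x\in\mathbb{F}_{q^2}$ and $t\in F$. All varieties below are taken over an algebraic closure $\Fb$, whose characteristic is denoted by $p_F$. In $\Fb[x_0,x_1,t]$ we set
\[
\delta=t^q-t,\qquad \delta_0=x_0-x_1^q,\qquad \delta_1=x_1-x_0^q.
\]
We need two lemmas. The first is an irreducibility statement.

\begin{lemma}\label{lem:irreducible}
Let $Q\in\Fb[x_0,x_1,t]$ be irreducible of degree $D\le q/6$, with $Q\notin\Fb[t]$. Then the polynomial $w^q-w-\delta_0\delta_1/\delta$ in $w$ is irreducible over the function field of the surface $Q=0$.
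\end{lemma}

\begin{proof}
Write $a=\delta_0\delta_1$ and suppose that the polynomial is reducible. Its Galois group is then a proper subgroup of $(F,+)$, so it lies in the kernel of $z\mapsto\operatorname{Tr}_{F/\mathbb{F}_{p_F}}(cz)$ for some $c\in F^\times$. If $w$ is a root, then $g=cw+(cw)^{p_F}+\dots+(cw)^{q/p_F}$ belongs to the function field, and
\begin{equation}\label{cob}
g^{p_F}-g=ca/\delta.
\end{equation}

We first find a plane curve of small degree on which $a$ is a $p_F$-th power. Let $P$ be the largest power of $p_F$, possibly $1$, with $Q\in\Fb[x_0^P,x_1^P,t]$. Then $Q(x_0,x_1,s^P)=Q_1(x_0,x_1,s)^P$ for a polynomial $Q_1$. It is irreducible, since the $P$-th powers of its factors would factor $Q$. With $t=s^P$, equation \eqref{cob} holds in the function field $\mathcal{K}$ of $Q_1=0$.

By the choice of $P$, some $\partial Q_1/\partial x_i$ is nonzero. Its degree in $s$ is less than $q$, so it remains nonzero at some $s=s_0\in F$. Hence $Q_1(x_0,x_1,s_0)$ has an irreducible factor whose multiplicity $\mu$ is prime to $p_F$. This factor defines a plane curve $C$ of degree $b\le D$. Summing over the prime divisors $v$ above $C$ on the normalization of $Q_1=0$, we have
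\[
\mu=\sum_v v(s-s_0)\,[\Fb(v):\Fb(C)]
\]
by \cite[Example 1.2.3]{Fu}. So for some $v$, both $v(s-s_0)$ and the residue degree are prime to $p_F$.

The polynomials $\delta_0,\delta_1$ are irreducible of degree $q>b$, so $v(a)=0$. Also $\delta=(s^q-s)^P$. Thus \eqref{cob} forces $v(g)<0$ and $p_F\,v(g)=-P\,v(s-s_0)$, whence $p_F\mid P$. In the identity
\[
ca=\bigl((s^q-s)^{P/p_F}g\bigr)^{p_F}-\delta g,
\]
the last term has positive valuation. Therefore $a$ is a $p_F$-th power in $\Fb(v)$. Since $\Fb(v)/\Fb(C)$ is separable, $a$ is a $p_F$-th power in $\Fb(C)$.

We now count the zeros of $a$ on the smooth projective model of $C$. There $d\delta_0=dx_0$, $d\delta_1=dx_1$, and
\[
0=da=\delta_1\,dx_0+\delta_0\,dx_1.
\]
The forms $dx_0,dx_1$ cannot both vanish, because $x_0,x_1$ generate $\Fb(C)$. By the last identity, neither vanishes. Each has at most $2b$ poles and the genus is at most $(b-1)(b-2)/2$, so each has at most $b(b-1)$ zeros.

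At a place at infinity, let $m$ be the larger of the pole orders of $x_0$ and $x_1$. Since $1\le m\le b<q$, both $\delta_0$ and $\delta_1$ have poles there, and one of these has order $qm$. The numbers $m$ sum to $b$, so $a$ has at least $qb$ zeros, all in the affine part. At a zero of $a$, let $\delta_0,\delta_1$ have orders $i,j$. Then $i+j\ge p_F\ge3$, and
\[
\operatorname{ord}dx_0+\operatorname{ord}dx_1\ge i+j-2\ge(i+j)/3.
\]
Summing gives $qb/3\le2b(b-1)$. This contradicts $b\le q/6$.
\end{proof}

The second lemma is the main estimate. We use the Hodge index theorem \cite[Theorem V.1.9]{Ha} in this form: if $H,\alpha$ are real divisor classes on a smooth projective surface, with $H^2>0$ and $\alpha\cdot H=0$, then $\alpha^2\le0$. By resolution of singularities for surfaces \cite{Li}, the same holds for real Cartier classes on any irreducible projective surface.

\begin{lemma}\label{lem:trace}
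Let $Q\in\Fb[x_0,x_1,t]$ be nonzero of degree $D\le q/6$, and let $m(x,t)$ be its order of vanishing at $(x,x^q,t)$. Then
\[
\sum_{x\in\mathbb{F}_{q^2},\ t\in F}m(x,t)\,|\E f(x,t)|^2\le2D\,\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Consider the Hermitian surface
\[
X=\{[v:y:\eta:w]\in\mathbb{P}^3:\ w^qv-wv^q=y\eta^q-y^q\eta\}.
\]
It is smooth of degree $q+1$, so by adjunction every line on it has self-intersection $1-q$. The group $G=(F,+)$ acts on $X$ by $w\mapsto w+cv$. For $x,\xi\in\mathbb{F}_{q^2}$ and $t,c\in F$, substitution shows that $X$ contains the lines given in the chart $X^\circ=\{v=1\}$ by
\[
L_{x,t,c}:\ y=x+t\eta,\ \ w=c+x^q\eta,\qquad\qquad
M_{\xi,c}:\ \eta=\xi,\ \ w=c-\xi^qy.
\]
The group $G$ translates the index $c$. Two distinct lines $M_{\xi,c}$ and $M_{\xi',c'}$ meet exactly when $\xi=\xi'$, and then they meet at infinity. The lines $L_{x,t,c}$ and $M_{\xi,c'}$ meet exactly when $c'=c+\Phi(x,t,\xi)$.

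Define the real divisor
\[
\phi=\sum_{\xi,c}h(\xi,c)M_{\xi,c},\qquad h(\xi,c)=\re\bigl(f(\xi)e(c)\bigr).
\]
Since $q$ is odd, $\sum_c(\re(ze(c)))^2=q|z|^2/2$ for all $z\in\mathbb{C}$. Using also $\sum_ch(\xi,c)=0$, we obtain
\begin{equation}\label{numbers}
\phi^2=-q\sum_{\xi,c}h(\xi,c)^2=-\tfrac12q^4\|f\|_2^2,\qquad
\phi\cdot L_{x,t,c}=q^2\re\bigl(e(c)\,\E f(x,t)\bigr).
\end{equation}

Next we turn $Q$ into a divisor. Let $\pi:T\to X$ be the $\mathbb{P}^1$-bundle of tangent directions, with tautological subbundle $\mathcal{O}_T(-1)\subset\pi^*T_X$. Put $N=\mathcal{O}_T(1)\otimes\pi^*\mathcal{O}_X(2)$. Over $X^\circ$, the slope $t=dy/d\eta$ identifies $T$ with $X^\circ\times\mathbb{P}^1$. Set
\[
x_0=y-t\eta,\qquad x_1=y^q-t\eta^q.
\]
Differentiating the equation of $X$ gives $dw=x_1\,d\eta$. The four forms
\[
v\,d\eta-\eta\,dv,\qquad y\,d\eta-\eta\,dy,\qquad v\,dw-w\,dv,\qquad v\,dy-y\,dv
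\]
are $G$-invariant global sections of $N$. Over $X^\circ$ they equal $d\eta$ times $1,x_0,x_1,t$, respectively. Substituting them in the homogenization of $Q$ gives a section of $N^{\otimes D}$.

\begin{claim}
This section is nonzero, and every irreducible component of its divisor $\Sigma$ is stable under $G$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $U=X^\circ\times(\mathbb{A}^1\setminus F)\subset T$. The components of its complement are the closures of $X^\circ\times\{t_0\}$ for $t_0\in F\cup\{\infty\}$, and the preimages of the lines of $X$ in the plane $v=0$. All of these are stable under $G$.

On $U$, put $\tilde w=w-x_1\eta$. Direct calculation gives
\[
\eta^q=\delta_1/\delta,\qquad \tilde w^q-\tilde w=\delta_0\eta^q=\delta_0\delta_1/\delta.
\]
Conversely, a solution $(x_0,x_1,t,\eta,\tilde w)$ of these equations with $\delta\ne0$ determines a point of $U$. Hence $U$ is obtained from the \'etale cover $\tilde w^q-\tilde w=\delta_0\delta_1/\delta$ of $\{\delta\ne0\}\subset\mathbb{A}^3$ by extracting a $q$-th root, which does not change the topology. In particular, the section is nonzero.

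By Lemma \ref{lem:irreducible}, each irreducible factor of $Q$ not in $\Fb[t]$ has an irreducible zero set in $U$. The zero set of a factor $t-t_0$ is empty or equal to $X^\circ\times\{t_0\}$. These sets are stable under $G$, because $x_0,x_1,t$ are invariant.
\end{proof}

Lift each line $L=L_{x,t,c}$ to the curve $\tilde L\subset T$ of its tangent directions. The lifts are smooth and pairwise disjoint, and $N\cdot\tilde L=-\deg T_L+2=0$. The normal bundle of $\tilde L$ is an extension of $N_{L/X}$ by $\operatorname{Hom}(T_L,N_{L/X})$. Its degree is therefore $(1-q)+(-1-q)=-2q$. On $\tilde L$ the functions $x_0,x_1,t$ take the constant values $x,x^q,t$. Hence the multiplicity $m_L$ of $\Sigma$ along $\tilde L$ is at least $m(x,t)$.

Let $Y\to T$ be the blow-up of all the curves $\tilde L$, with exceptional divisors $E_L$. We use the same letters for divisors on $X$ or $T$ and for their pullbacks to $Y$. The strict transform $\tilde\Sigma$ has class $DN-\sum_Lm_LE_L$. Put
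\[
\alpha=\phi+\sum_L\lambda_LE_L,\qquad \lambda_L=\frac{\phi\cdot L}{2q}.
\]
The group $G$ acts on $Y$, and the translates of $\alpha$ sum to zero. Choose a $G$-invariant ample class $H$ on $Y$. Each component $S$ of $\tilde\Sigma$ is stable under $G$, so averaging gives $\alpha\cdot H\cdot S=0$. The Hodge index theorem on $S$ now gives $\alpha^2\cdot S\le0$. Summing over components, $\alpha^2\cdot\tilde\Sigma\le0$.

It remains to compute this number. Since $N$ has degree one on the fibres of $\pi$, the product $\phi^2\cdot N$ on $Y$ equals $\phi^2$ on $X$. The standard formulas for blowing up a smooth curve in a threefold give
\[
\phi^2\cdot E_L=\phi\cdot N\cdot E_L=0,\qquad
\phi\cdot E_L^2=-\phi\cdot L,\qquad N\cdot E_L^2=0,\qquad E_L^3=2q.
\]
Therefore
\[
0\ge\alpha^2\cdot\tilde\Sigma
=D\phi^2+\sum_Lm_L\bigl(2\lambda_L\,\phi\cdot L-2q\lambda_L^2\bigr)
=D\phi^2+\frac1{2q}\sum_Lm_L(\phi\cdot L)^2.
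\]
Replacing $m_L$ by $m(x,t)$, inserting \eqref{numbers} and summing over $c$, we find
\[
\tfrac14q^4\sum_{x,t}m(x,t)|\E f(x,t)|^2\le\tfrac12q^4D\|f\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
Assume $\|f\|_2=1$. Put $u=\E f$ and
\[
m(x,t)=\left\lfloor\frac{q\,|u(x,t)|}{12\,\|u\|_3}\right\rfloor.
\]
Vanishing to order $m$ at a point of $\Fb^3$ imposes $\binom{m+2}3\le m^3$ linear conditions, and $\sum m(x,t)^3\le q^3/1728$. The polynomials of degree at most $q/6$ form a space of dimension greater than $q^3/1296$. So a nonzero one vanishes to order at least $m(x,t)$ at each point $(x,x^q,t)$. Lemma \ref{lem:trace} and Plancherel's theorem give
\[
\frac q3\ge\sum m|u|^2\ge\frac q{12}\|u\|_3^2-\|u\|_2^2=\frac q{12}\|u\|_3^2-q.
\]
Thus $\|u\|_3\le4$.
\end{proof}

\section{A Bound for the Paraboloid in Higher Dimensions}

We now reach the exponent $r_n$ in every dimension. A logarithmic loss is harmless here, in view of Theorem \ref{thm:transfer}.

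\begin{proposition}\label{prop:higher}
For every $n\ge2$ and every field of odd order, $\R(2\to r_n)\ll\log q$.
\end{proposition}

\subsection{A Lemma on Weighted Lines}

A pair $\ell=(\alpha,y)\in F^k\times F^k$ determines a line in $F^k\times F$, with points $\ell(t)=(y-t\alpha,t)$. Exactly $q^k$ such lines pass through each point. Exactly one joins any two points with different last coordinates.

\begin{lemma}\label{lem:lines}
Let $\LL$ be a nonempty set of such lines. For $\ell\in\LL$, let $w_\ell:F\to[0,1]$ satisfy $\sum_tw_\ell(t)\le W$. Define
\[
B(b,t)=|\LL|^{-1/2}\sum_{\ell\in\LL,\ \ell(t)=(b,t)}w_\ell(t).
\]
Then, for $0<\gamma\le1$,
\[
\frac1{|\LL|}\sum_{\ell\in\LL}\sum_{t\in F}B(\ell(t))^\gamma\le q^{k\gamma/2}+q^{1-\gamma}W^\gamma.
\]
\end{lemma}

\begin{proof}
We have $B\le|\LL|^{-1/2}\min(|\LL|,q^k)\le q^{k/2}$. For each $\ell$, let $S_\ell$ be the sum of the numbers $B(\ell(t))$ with one largest term omitted. By H\"older's inequality,
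\[
\sum_tB(\ell(t))^\gamma\le q^{k\gamma/2}+q^{1-\gamma}S_\ell^\gamma.
\]
Every retained term is at most the omitted one, so $S_\ell^2\le\sum_{s\ne t}B(\ell(s))B(\ell(t))$. Since two points determine a line,
\[
\sum_{\ell\in\LL}S_\ell^2\le\Bigl(\sum_{b,t}B(b,t)\Bigr)^2\le|\LL|W^2.
\]
By concavity, the average of $S_\ell^\gamma$ is at most $W^\gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:higher}}

By Witt's decomposition, a linear change of variables takes the quadratic form to
\[
\alpha\cdot\alpha^*+A(\zeta),\qquad(\alpha,\alpha^*,\zeta)\in F^k\times F^k\times F^j,
\]
where $j=n-1-2k\in\{0,1,2\}$ and $A$ is anisotropic. If $j=0$, the proposition is the Stein--Tomas estimate $\R(2\to\frac{2(n+1)}{n-1})\ll1$ of \cite{MT}.

Otherwise, let $\E_A$ be the extension operator for the graph of $A$, and put $s=2+2/j$. Then
\begin{equation}\label{base}
\|\E_Ag\|_s\ll\|g\|_2.
\end{equation}
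For $j=1$ this is the $L^2\to L^4$ estimate for the parabola \cite{MT}. For $j=2$, the field has $-1$ as a nonsquare and $A$ is equivalent to a sum of two squares, so \eqref{base} is Proposition \ref{prop:three}. This settles the case $k=0$. We may therefore assume $k,j\ge1$. Write
\[
r=r_n=2+\gamma,\qquad \gamma=\frac2{k+j}\le1.
\]

Let $\|f\|_2=1$. For each line $\ell=(\alpha,y)$ define
\[
f_\ell(\zeta)=q^{-3k/2}\sum_{\alpha^*}f(\alpha,\alpha^*,\zeta)e(y\cdot\alpha^*),\qquad
U_\ell=\E_Af_\ell,\qquad \mu_\ell=\|f_\ell\|_2^2.
\]
The map $f\mapsto(f_\ell)_\ell$ is a linear bijection. Plancherel's theorem gives $\sum_\ell\mu_\ell=1$, and $\sum_z|U_\ell(z,t)|^2=\mu_\ell$ for every $t$. Moreover,
\begin{equation}\label{split}
\E f(a,b,z,t)=q^{-k/2}\sum_\alpha e(a\cdot\alpha)\,U_{(\alpha,\,b+t\alpha)}(z,t).
\end{equation}

The lines with $\mu_\ell\le q^{-2n}$ contribute at most $1$ to $\|\E f\|_2$, and hence to $\|\E f\|_r$. The other lines fall into $O(\log q)$ classes on which $\mu_\ell$ varies by at most a factor of two. It therefore suffices to prove $\|\E f\|_r\ll1$ when $f_\ell=0$ outside a set $\LL$, and $0<\mu_\ell\le2/|\LL|$ on $\LL$.

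For $\ell\in\LL$ put $h_\ell(t)=\mu_\ell^{-s/2}\|U_\ell(\cdot,t)\|_s^s$ and $w_\ell=h_\ell^{j/2}$. Then $0\le w_\ell\le1$. By \eqref{base} we have $\sum_th_\ell(t)\ll1$, so $\sum_tw_\ell(t)\le W$ with $W\ll q^{1-j/2}$. Since $2\le r\le s$, H\"older's inequality gives
\[
\|U_\ell(\cdot,t)\|_r^r\le\mu_\ell^{r/2}w_\ell(t)^\gamma,
\qquad\text{that is,}\qquad
\|U_\ell(\cdot,t)\|_r^{r'}\le\mu_\ell^{\frac1{1+\gamma}}\bigl(\mu_\ell^{1/2}w_\ell(t)\bigr)^{\frac\gamma{1+\gamma}}.
\]
Fix $(b,t)$. Apply to \eqref{split} the Hausdorff--Young inequality in $a$, Minkowski's inequality in $z$, and H\"older's inequality. With $\ell$ running over the lines of $\LL$ through $(b,t)$, we get
\begin{align*}
\sum_{a,z}|\E f(a,b,z,t)|^r
&\le q^{-k\gamma/2}\Bigl(\sum_\ell\|U_\ell(\cdot,t)\|_r^{r'}\Bigr)^{1+\gamma}\\
&\le q^{-k\gamma/2}\Bigl(\sum_\ell\mu_\ell\Bigr)\Bigl(\sum_\ell\mu_\ell^{1/2}w_\ell(t)\Bigr)^\gamma.
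\end{align*}
Now sum over $(b,t)$ and use $\mu_\ell\le2/|\LL|$. Lemma \ref{lem:lines} yields
\[
\|\E f\|_r^r\ll\frac{q^{-k\gamma/2}}{|\LL|}\sum_{\ell\in\LL}\sum_tB(\ell(t))^\gamma
\ll q^{-k\gamma/2}\bigl(q^{k\gamma/2}+q^{1-j\gamma/2}\bigr).
\]
The right side equals $2$, because $1-j\gamma/2=k\gamma/2$. \qed

\section{Exact Norms and Maximizers}

In Section \ref{sec:transfer} we assume the hypotheses of Theorem \ref{thm:transfer}, and $o(1)$ denotes a quantity tending to zero as $q\to\infty$ in the given family.

\subsection{Proof of Theorem \ref{thm:transfer}}\label{sec:transfer}

Testing the hypothesis on a constant and on a point mass gives $r_0\ge2n/(n-1)$ and $r_0\ge np'/(n-1)$. Hence
\begin{equation}\label{room}
r>s:=\max(2,p'),\qquad (n-1)(r-2)/2>1,\qquad \beta=o(1).
\end{equation}
The first lemma shows that a large $L^r$ norm requires a high peak.

\begin{lemma}\label{lem:peak}
Uniformly over $\|f\|_p=1$, we have
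\[
\|\E f\|_r^r\le(1+o(1))\|\E f\|_\infty^{r-s}+o(1).
\]
In particular, $\R(p\to r)\le1+o(1)$.
\end{lemma}

\begin{proof}
Let $u=\E f$, $\tau=q^{-1/(4r_0)}$ and $\Lambda=\{x:|u(x)|>\tau\}$. By hypothesis, $\sum|u|^{r_0}\le q^{o(1)}$. Hence
\[
\sum_{x\notin\Lambda}|u(x)|^r\le\tau^{r-r_0}q^{o(1)}=o(1),\qquad |\Lambda|\le q^{1/4+o(1)}.
\]
The squared norm of $\E:L^2(d\sigma)\to\ell^2(\Lambda)$ equals the norm of the matrix $(K(x-y))_{x,y\in\Lambda}$. By \eqref{kernel}, this is at most $1+|\Lambda|q^{-1/2}=1+o(1)$.

It follows that $\sum_\Lambda|u|^s\le1+o(1)$. For $p\ge2$ this uses $\|f\|_2\le\|f\|_p$. For $p<2$ it uses Riesz--Thorin interpolation with $\R(1\to\infty)=1$. The stated inequality follows, and the last assertion holds because $\|u\|_\infty\le1$.
\end{proof}

The second lemma compares the two sides of the extension inequality near a constant function.

\begin{lemma}\label{lem:local}
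Suppose that $\int h\,d\sigma=0$ and $\|h\|_p\le3$, and let
\[
\Delta=\int|h|^2(1+|h|)^{p-2}\,d\sigma.
\]
There is $c_p>0$ such that
\begin{equation}\label{convex}
\|1+h\|_p^p\ge1+c_p\Delta,\qquad \|h\|_p^{\max(2,p)}\ll\Delta,
\end{equation}
and
\begin{equation}\label{taylor}
\|\E(1+h)\|_r^r\le1+\beta+o(1)\Delta+O\bigl(\Delta^{r/\max(2,p)}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For $z\in\mathbb{C}$ we have
\[
|1+z|^p\ge1+p\re z+c_p|z|^2(1+|z|)^{p-2}.
\]
This follows from Taylor's theorem near zero, from growth near infinity, and from strict convexity elsewhere. Integration gives the first part of \eqref{convex}. If $p\ge2$, then both $\|h\|_2^2$ and $\|h\|_p^p$ are at most $\Delta$. If $p<2$, H\"older's inequality gives $\|h\|_p^2\le\Delta(1+\|h\|_p)^{2-p}\ll\Delta$. This proves \eqref{convex}.

Put $v=\E h$, so that $v(0)=0$. Since $r>2$, Taylor's theorem at each $x\ne0$ gives
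\begin{align*}
\|K+v\|_r^r\le1+\beta&+r\re\sum_{x\ne0}|K|^{r-2}\overline Kv\\
&+O\Bigl(\sum_{x\ne0}|K|^{r-2}|v|^2+\|v\|_r^r\Bigr).
\end{align*}
By \eqref{kernel}, $|K|$ takes only one nonzero value away from the origin. The linear term is therefore a multiple of $\sum_x\overline Kv=q\int h\,d\sigma=0$.

If $p\ge2$, Plancherel's theorem bounds the quadratic term by
\[
q^{1-(n-1)(r-2)/2}\|h\|_2^2.
\]
If $p<2$, H\"older's inequality and Lemma \ref{lem:peak} bound it by
\[
\beta^{(r-2)/r}\|v\|_r^2\ll\beta^{(r-2)/r}\|h\|_p^2.
\]
In both cases it is $o(1)\Delta$, by \eqref{room}. Finally, Lemma \ref{lem:peak} and \eqref{convex} give $\|v\|_r^r\ll\|h\|_p^r\ll\Delta^{r/\max(2,p)}$.
\end{proof}

Suppose that \eqref{stable} fails for every $c>0$ in arbitrarily large fields. Then there is a sequence of fields with $q\to\infty$, and functions with $\|f\|_p=1$, such that
\begin{equation}\label{contra}
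\|\E f\|_r^r>1+\beta-o(1)\,d(f)^{\max(2,p)}.
\end{equation}
Since $d(f)\le1$, Lemma \ref{lem:peak} implies that $\mu:=\|\E f\|_\infty$ tends to $1$. Multiplying $f$ by a character and a unimodular constant changes neither side of \eqref{contra}, so we may assume $\E f(0)=\mu$. Then
\[
f=\mu(1+h),\qquad \int h\,d\sigma=0,\qquad \|1+h\|_p=\mu^{-1}=1+o(1).
\]
Lemma \ref{lem:local} applies, and \eqref{convex} shows that $\Delta=o(1)$. As $r>\max(2,p)$, the error terms in \eqref{taylor} total $o(1)\Delta$. Hence, for large $q$,
\[
\|\E f\|_r^r=\frac{\|\E(1+h)\|_r^r}{\|1+h\|_p^r}
\le\frac{1+\beta+o(1)\Delta}{1+c_p\Delta}\le1+\beta-\tfrac12c_p\Delta.
\]
But $d(f)^{\max(2,p)}\le\|h\|_p^{\max(2,p)}\ll\Delta$, which contradicts \eqref{contra}. This proves \eqref{stable}.

Together with \eqref{lower}, inequality \eqref{stable} gives the norm and the maximizers for the exponent $p$. If $\tilde p\ge p$, then $\|f\|_p\le\|f\|_{\tilde p}$, with equality for characters. So the same conclusions hold for $\tilde p$. \qed

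\subsection{Proofs of Theorems \ref{thm:three} and \ref{thm:all}}

For fixed $n$ there are at most two values of $r_n$, and we treat the corresponding families of fields separately. Let $1<p\le2$. Interpolating Proposition \ref{prop:higher} with $\R(1\to\infty)=1$ gives
\[
\R(p\to r_0)\ll\log q,\qquad r_0=r_np'/2\ge p.
\]
Theorem \ref{thm:transfer} now proves Theorem \ref{thm:all} for $p\le2$. Its case $p=2$, $\tilde p>2$ covers the remaining exponents.

When $n=3$ and $-1$ is not a square we have $r_n=3$, so this also proves the exact formula and the description of maximizers in Theorem \ref{thm:three}. The bound $\R(p\to r)\le4$ on the closed range follows from Proposition \ref{prop:three}, by interpolation with $\R(1\to\infty)=1$ and monotonicity. \qed

\end{document}
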